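\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\begin{abstract}
Let $X$ be a compact metric space of topological dimension at least $k\geq 2$. We show that if the Hausdorff dimension of $X$ is close to $k$, then at some scale $X$ contains a ball of a $k$-dimensional normed space, up to an error which is small compared with the radius. The constants do not depend on $X$. This extends the Bishop--Jones dimension gap for wiggly continua to higher dimensions in arbitrary metric spaces. The theorem follows from a decay estimate for the Hausdorff content of topologically essential sets. The same estimate shows that the distortion of the $k$-dimensional grids in any metric space is either bounded or grows polynomially.
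\end{abstract}

\title{Stability of Szpilrajn's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Szpilrajn's inequality \cite{Sz} says that the Hausdorff dimension $\dim_HX$ of a compact metric space is at least its topological dimension $\dim X$. This paper concerns spaces for which the two are nearly equal. A continuum of Hausdorff dimension close to $1$ must be almost straight somewhere, by theorems of Bishop--Jones in the plane and of Azzam in metric spaces \cite{BJ,Az}. We solve the corresponding problem in higher dimensions.

We need one definition; other notation is collected in Section~\ref{sec_prelim}. Throughout, $k\geq2$ is an integer and $0<\eta<1$. An {\bf $\eta$-flat $k$-disc of radius $r>0$} in a metric space $X$ is a map $\phi:D\to X$, where $D$ is the closed unit ball of some norm $\|\cdot\|$ on $\R^k$, such that
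$$
\big|\,d(\phi(v),\phi(w))-r\|v-w\|\,\big|\leq\eta r\qquad\text{for all }v,w\in D\,.
$$
The map need not be continuous. When $\eta$ is small, its restriction to a fine grid in $D$ has bilipschitz distortion close to $1$.

\begin{theorem}\label{thm_main}
There is an $\eps=\eps(k,\eta)>0$ such that every compact metric space $X$ with
$$
\dim X\geq k\qquad\text{and}\qquad\dim_HX<k+\eps
$$
contains an $\eta$-flat $k$-disc.
\end{theorem}

No doubling, measure theoretic or quantitative topological assumption is made. The theorem applies, for instance, to the image of any injective $\alpha$-H\"older map from the $k$-cube to a metric space, provided $\alpha>k/(k+\eps)$. Normed balls show that all norms have to be allowed, and snowflaked cubes show that $\eps$ must tend to $0$ with $\eta$. Our proof uses compactness and gives no explicit value for $\eps$.

For subsets of Euclidean space we get a statement which is independent of the ambient dimension:

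\begin{corollary}\label{cor_hilbert}
There is an $\eps=\eps(k,\eta)>0$ with the following property. If $X$ is a compact subset of a Hilbert space with $\dim X\geq k$ and $\dim_HX<k+\eps$, then for some $r>0$ the $\eta r$-neighborhood of $X$ contains a round affine $k$-disc of radius $r$.
\end{corollary}

Call a compact space $X$ {\bf approximately self-similar} if there are $L,r_0>0$ such that every ball of radius $r\leq r_0$, with the metric $d/r$, has an $L$-bilipschitz embedding in $X$. Boundaries of hyperbolic groups with visual metrics are examples.

\begin{corollary}\label{cor_selfsimilar}
Let $X$ be approximately self-similar. Then either $X$ contains a bilipschitz copy of the $k$-cube, or there is an $\eps>0$ such that every compact $Y\subset X$ with $\dim Y\geq k$ has $\dim_HY\geq k+\eps$.
\end{corollary}

We say that a ball $B(x,r)$ is {\bf $\eta$-flat} if it lies in the $\eta r$-neighborhood of the image of an $\eta$-flat $k$-disc $\phi$ of radius $r$ with $\phi(0)=x$. The space in Theorem~\ref{thm_main} need not have any flat balls. To see this, take a $k$-cube in $\R^{k+1}$ and add, for every $j$, a copy of a $2^{-j}$-net of the cube at height $2^{-j}$. Flat balls do exist if the topological hypothesis holds uniformly, in terms of the Urysohn width $\UW_{k-1}$:

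\begin{theorem}\label{thm_balls}
For every $a>0$ there is an $\eps=\eps(k,\eta,a)>0$ with the following property. Suppose that $X$ is a nonempty compact metric space, $r_0>0$, and
$$
\UW_{k-1}(\bar B(x,r))\geq ar\qquad\text{for all }x\in X,\ 0<r\leq r_0\,.
$$
If no ball in $X$ is $\eta$-flat, then $\dim_HX\geq k+\eps$.
\end{theorem}

Theorem~\ref{thm_main} also has a counterpart for finite spaces. Let $Q_n=\{-n,\ldots,n\}^k$ with the Euclidean metric, and let $c_X(Q_n)\in[1,\infty]$ be the infimum of the bilipschitz distortions of embeddings $Q_n\to X$.

\begin{theorem}\label{thm_grids}
There are $c,\gamma>0$, depending only on $k$ and $\eta$, such that $c_X(Q_n)\geq cn^\gamma$ for all $n\geq1$ whenever $X$ contains no $\eta$-flat $k$-disc. Consequently, every metric space $X$ satisfies one of the following:
\begin{enumerate}
\item $c_X(Q_n)\leq\sqrt k$ for all $n$.
\item There are $c,\gamma>0$ such that $c_X(Q_n)\geq cn^\gamma$ for all $n$.
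\end{enumerate}
\end{theorem}

The closest earlier results need more structure. David \cite{Da} proved a dimension gap for uniformly nonflat subsets of $\R^N$ which satisfy a topological nondegeneracy condition at all locations and small scales, and Villa \cite{Vi} gave a quantitative version. Theorem~\ref{thm_balls} is the metric analog of David's theorem. Bonk--Kleiner \cite{BK} showed that a compact Ahlfors $k$-regular space of topological dimension $k$ has a weak tangent bilipschitz to $\R^k$. If $\h^k(X)<\infty$, then Theorem~\ref{thm_main} follows from work of Bate \cite{Ba}, whose lower density assumption was removed by Bate--Weigt \cite{BW}. These results leave open even the case $\dim_HX=k$, since $\h^k$ need not be $\sigma$-finite on such a space.

\subsection*{Background and historical notes}
Bishop and Jones \cite{BJ} proved that a planar continuum which deviates from a line by a fixed proportion at all locations and scales has dimension larger than $1$, and they applied this to limit sets of Kleinian groups. Bishop and Tyson \cite{BT} asked for a version in metric spaces, which was found by Azzam \cite{Az}. In dimension one the gap is known to be at least quadratic in the appropriate measure of nonflatness.

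Dichotomies such as Theorem~\ref{thm_grids} go back to Matou\v sek \cite{Ma}, who showed that a map of bounded distortion on a large grid is nearly isometric, for some norm, on a subgrid. For $k=1$ the polynomial dichotomy is known; see \cite{Me,MN}. For $k\geq2$ one can apply quantitative metric differentiation \cite{AS}. However, an error which is small compared with the Lipschitz constant may still exceed the lower bilipschitz constant. The number of scales used therefore grows with the distortion, and such arguments give at best a power of $\log n$. The polynomial dichotomy fails for balls in the discrete Heisenberg group, whose distortion in Hilbert space has order $\sqrt{\log n}$ \cite{ANT}.

\subsection*{Discussion of the proof}
We place $X$ in $\ell^\infty$ and fix a Lipschitz map $f:\ell^\infty\to\R^k$ whose zeros on $X$ cannot be removed. Compact sets with this property are called essential. Let $V(s)$ be the infimum of $\sum r_i^k$ over families of balls which cover some essential set, have radii at most $s$, and have centers within distance $s$ of $X$. The essential set is allowed to vary with $s$.

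The main step is to show that if $X$ has no flat discs, then $V(Ks)\leq(1-K^{-1})V(s)$ for some large $K$. If this fails, an efficient cover at scale $s$ is almost minimizing under modifications at much larger scales. An isoperimetric inequality then gives upper and lower density bounds on most of the cover, although $X$ itself may be far from doubling. We can thus pass to a limit of finite $\h^k$-measure. If the limit has dimension $k$, it contains flat discs. If it has smaller dimension, a definite part of the cover can be collapsed to a $(k-1)$-dimensional polyhedron, contrary to almost minimality.

The second step is to iterate this estimate. A cover which witnesses small Hausdorff dimension has balls of very different sizes. We therefore introduce a region $\Om$ which does not have to be covered, and keep each ball in $\Om$ until the iteration reaches its scale.

Several ingredients come from earlier work. Comparing a set with an auxiliary almost minimizer is David's idea \cite{Da}; his argument relies on Federer--Fleming projections and uniform rectifiability in $\R^N$. We obtain lower density bounds from a filling inequality as in Gromov \cite{Gr} and Wenger \cite{We}, and the latter also passes to a rectifiable limit to find normed pieces. The two substantial theorems we use are the filling inequality for Hausdorff content of Liokumovich--Lishak--Nabutovsky--Rotman \cite{LLNR} and Bate's perturbation theorem \cite{Ba}.

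\subsection*{Organization of the paper}
Section~\ref{sec_prelim} contains the background results. We prove the decay estimate in Section~\ref{sec_decay}, and Theorem~\ref{thm_main} and its corollaries in Section~\ref{sec_main}. Theorems~\ref{thm_balls} and \ref{thm_grids} are treated in Sections~\ref{sec_balls} and \ref{sec_grids}.

\section{Preliminaries}\label{sec_prelim}

\subsection*{Notation}
\begin{itemize}
\item $E=\ell^\infty$, and $|\cdot|$ is the sup norm on $E$ or on $\R^k$. Every compact metric space embeds isometrically in $E$. Lipschitz maps into $E$ or $(\R^k,|\cdot|)$ extend from subsets with the same constant.
\item $B(z,r)$ and $\bar B(z,r)$ are open and closed balls, and $N_t(A)$ is the open $t$-neighborhood of $A$. Truncating coordinates gives a $1$-Lipschitz retraction of $E$ onto any closed ball.
\item The {\bf cost} of a family of balls of radii $r_i$ is $\sum_ir_i^k$.
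\item $\h^k$ is Hausdorff measure. The content $\HC_m(A)$ of $A\subset E$ is the infimum of $\sum_ir_i^m$ over countable covers of $A$ by open balls.
\end{itemize}

We use two standard facts. First, from a finite family of balls one can select balls $B(z_a,t_a)$ with disjoint closures such that the balls $B(z_a,3t_a)$ contain all the original centers; we call this a {\bf Vitali subfamily}. Second, a uniformly bounded, uniformly totally bounded sequence of compact spaces has a subsequence which embeds isometrically in one compact space and converges there in the Hausdorff metric (Gromov's compactness theorem).

\subsection{Dimension and essential sets}
For a compact metric space $Y$, the width $\UW_{k-1}(Y)$ is the infimum of those $\de$ for which $Y$ has a finite open cover by sets of diameter at most $\de$, no $k+1$ of which have a common point. Thus $\dim Y\leq k-1$ if and only if $\UW_{k-1}(Y)=0$. Shrinking such a cover to a closed cover and using compactness gives:

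\begin{lemma}\label{lem_cover}
Let $Y$ be a closed subset of a compact metric space $W$, with $\UW_{k-1}(Y)<\de$. Then $Y$ is a finite union of nonempty compact sets $C_j$ of diameter less than $\de$ such that, for all small $\la>0$, no point of $W$ lies within distance $3\la$ of $k+1$ of the sets $C_j$.
\end{lemma}

\begin{definition}
Let $f$ be a continuous $\R^k$-valued map on a metric space. A compact subset $Y$ is {\bf essential} for $f$ if there is no continuous map $g:Y\to\R^k\setminus\{0\}$ which agrees with $f$ on $Y\cap\{|f|\geq1\}$.
\end{definition}

\begin{lemma}[Properties of essential sets]\label{lem_essential}
\mbox{}
\begin{enumerate}
\item If $Y\subset E$ is essential for $f:E\to\R^k$, and $F:Y\to E$ is continuous and equal to the identity on $Y\cap\{|f|\geq1\}$, then $F(Y)$ is essential.
\item If $Y$ is essential, then $f(Y)\supset(-1,1)^k$.
\item If $Y$ is essential, then every continuous $g:Y\to\R^k$ with $|g-f|<\frac12$ has a zero.
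\item A compact metric space $Y$ with $\dim Y\geq k$ is essential for some Lipschitz map $f:Y\to\R^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). If $g$ shows that $F(Y)$ is not essential, then $g\circ F$ shows the same for $Y$.

(2). If $q\in(-1,1)^k$ were omitted, we could compose $f$ with a homeomorphism of $\R^k$ which sends $q$ to $0$ and is the identity outside $(-1,1)^k$.

(3). Let $\chi:Y\to[0,1]$ be continuous, with $\chi=1$ where $|f|\leq\frac12$ and $\chi=0$ where $|f|\geq1$. Then $f+\chi(g-f)$ has a zero. At this point $|f|<\frac12$, so $g$ vanishes there.

(4). By Alexandroff's characterization of dimension \cite[Chapter VI]{HW}, there are a closed set $A\subset Y$ and a continuous map $f_0:A\to\{|v|=2\}$ with no continuous extension $Y\to\R^k\setminus\{0\}$. Choose a Lipschitz map $f:Y\to\R^k$ with $|f-f_0|<1$ on $A$. Then $|f|>1$ on $A$, and $f|_A$ is homotopic to $f_0$ in $\R^k\setminus\{0\}$. By Borsuk's homotopy extension theorem, $f|_A$ has no extension without zeros.
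\end{proof}

\subsection{Hausdorff content}
We use the two main theorems of \cite{LLNR}, in the following special cases.

\begin{theorem}[Liokumovich--Lishak--Nabutovsky--Rotman]\label{thm_llnr}
There is a constant $I=I(k)$ such that for every compact $Y\subset E$:
\begin{enumerate}
\item If $Y_0\subset Y$ is closed and $\HC_{k-1}(Y_0)<b$, then there is a continuous map $F:Y\to E$, equal to the identity on $Y_0$, with $\HC_k(F(Y))<Ib^{k/(k-1)}$.
\item $\UW_{k-1}(Y)\leq I\,\HC_k(Y)^{1/k}$.
\end{enumerate}
\end{theorem}

\subsection{Rectifiability}
A set is {\bf purely $k$-unrectifiable} if it meets every Lipschitz image of a subset of $\R^k$ in an $\h^k$-null set. The next statement is part of \cite[Theorem 1.1]{Ba}.

\begin{theorem}[Bate]\label{thm_bate}
Let $S$ be a compact metric space and $S_0\subset S$ a purely $k$-unrectifiable Borel set. Suppose that $\h^k(S_0)<\infty$ and that
$$
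\liminf_{t\to0}t^{-k}\h^k(S_0\cap B(y,t))>0
$$
for $\h^k$-a.e. $y\in S_0$. Then the maps $g$ with $\h^k(g(S_0))=0$ are uniformly dense in the space of $1$-Lipschitz maps from $S$ to Euclidean $\R^k$.
\end{theorem}

If a Borel set $S_0\subset S$ is not purely $k$-unrectifiable, then by Kirchheim \cite{Ki}, for every $\Lambda>1$ there are a norm on $\R^k$, a compact set $A\subset\R^k$ of positive measure, and an embedding $(A,\|\cdot\|)\to S_0$ which is $\Lambda$-Lipschitz together with its inverse. Combining these results we obtain:

\begin{lemma}\label{lem_flat}
Let $S$ be a compact metric space and $S_0\subset S$ an open set with $\h^k(S_0)<\infty$. Suppose that for some $c>0$,
\begin{equation}\label{eqn_lower}
\h^k(B(y,t))\geq ct^k\qquad\text{for all }y\in S_0,\ 0<t<\tfrac18\,.
\end{equation}
If $S_0$ contains a compact set of dimension at least $k$, then there are $\eta$-flat $k$-discs $\phi:D\to S_0$ of arbitrarily small radius $r$ such that
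$$
B(\phi(0),(1+\eta)r)\subset N_{2\eta r}(\phi(D))\,.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_essential}(4), some compact subset of $S_0$ is essential for a Lipschitz map $f:S\to\R^k$. If $S_0$ were purely $k$-unrectifiable, Theorem~\ref{thm_bate}, applied to a multiple of $f$, would give a continuous $g$ with $|g-f|<\frac14$ and $g(S_0)$ null. After adding a small constant, $g$ would have no zero on $S_0$. This contradicts Lemma~\ref{lem_essential}(3).

Hence for any $\Lambda>1$ there is an embedding $h:A\to S_0$ as above. For $\h^k$-a.e. $y\in h(A)$ we have
$$
\h^k(B(y,t)\setminus h(A))=o(t^k)
$$
by \cite[2.10.19]{Fe}. Choose such a point $y=h(a)$ for which $a$ is a Lebesgue density point of $A$. By \eqref{eqn_lower}, every point of $B(y,2r)$ lies within distance $o(r)$ of $h(A)$ as $r\to0$.

For $v\in D$ let $a_v\in A$ be a point nearest to $a+rv$, and put $\phi(v)=h(a_v)$. Since $\|a_v-a-rv\|=o(r)$ uniformly in $v$, the additive error of $\phi$ is at most $2(\Lambda-1)r+o(r)$. A point of $B(y,(1+\eta)r)$ is $o(r)$-close to some $h(a')$ with $\|a'-a\|\leq\Lambda(1+\eta)r+o(r)$. Its distance from $\phi(D)$ is therefore at most $\Lambda(\Lambda(1+\eta)-1)r+o(r)$. Now take $\Lambda$ close to $1$ and then $r$ small.
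\end{proof}

\section{Decay of the content of essential sets}\label{sec_decay}

Fix a subset $X\subset E$ and a continuous map $f:E\to\R^k$. A ball $B(z,r)\subset E$ is {\bf $s$-admissible} if $r\leq s$ and $\dist(z,X)\leq s$. For an open set $\Om\supset\{|f|\geq1\}$, let
$$
V(s,\Om)\in[0,\infty]
$$
be the infimum of the costs of finite families of $s$-admissible balls which cover $Y\setminus\Om$ for some essential set $Y\subset E$. This section is devoted to the following estimate.

\begin{proposition}\label{prop_decay}
There is a $K=K(k,\eta)\geq40$ such that if $X$ contains no $\eta$-flat $k$-disc, then for all $f$, $\Om$ and $s>0$,
\begin{equation}\label{eqn_decay}
V(Ks,N_{Ks/4}(\Om))\leq(1-K^{-1})\,V(s,\Om)\,.
\end{equation}
\end{proposition}

\subsection{Almost minimal covers}\label{subsec_covers}
Suppose that \eqref{eqn_decay} fails for some data with $K\geq40$. After rescaling $E$ we may assume that $Ks=40$; in particular $s\leq1$. We can then choose an essential set $Y$ and a finite family $\B=\{B(z_i,r_i)\}$ of $s$-admissible balls covering $Y\setminus\Om$, whose cost $m$ satisfies
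\begin{equation}\label{eqn_minimal}
V(40,N_{10}(\Om))>m-\frac mK\,.
\end{equation}
The left hand side is at most $m$, so $m>0$. We call the points $z_i$ {\bf centers}, and define the measure
$$
\nu=\sum_ir_i^k\,\de_{z_i}\,.
$$

Let $z$ be a center with $\dist(z,\Om)\geq9$, and let $0<t\leq1$. A {\bf surgery at $(z,t)$} consists of a continuous map $F:Y\cap\bar B(z,t)\to E$ which is the identity on $Y\cap\partial B(z,t)$, together with a finite family $\B'$ of $40$-admissible balls covering the image of $F$. A ball of $\B$ is {\bf inner} if $|z_i-z|+r_i\leq t$. The {\bf gain} of the surgery is the cost of the inner balls minus the cost of $\B'$.

Suppose that surgeries are given on finitely many disjoint closed balls. Their maps, extended by the identity, define a continuous map on $Y$ whose image $Y'$ is essential by Lemma~\ref{lem_essential}(1). Replacing the inner balls by the new families gives a cover of $Y'\setminus\Om$. Thus \eqref{eqn_minimal} implies that
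\begin{equation}\label{eqn_gains}
\text{the sum of the gains is less than }m/K\,.
\end{equation}

We fix three constants which depend only on $k$. Choose $c_0\in(0,1)$ so small that
\begin{equation}\label{eqn_c0}
(I+1)(13c_0)^{k/(k-1)}\leq\tfrac12\,6^{-k}c_0\,,
\end{equation}
and put
$$
M=2\cdot4^k\,,\qquad\kappa=\frac{c_0}{2\cdot10^kM}\,.
$$

\begin{definition}
A center $z$ is {\bf good} if:
\begin{enumerate}
\item[(a)] $\dist(z,\Om)\geq9$.
\item[(b)] $\nu(B(z,t))\leq Mt^k$ for all $t\in[s,4]$.
\item[(c)] For every $t\in(0,1]$, every surgery at $(z,t)$ has gain less than $\kappa\,\nu(B(z,3t))$.
\end{enumerate}
We denote the set of good centers by $G$.
\end{definition}

\begin{lemma}\label{lem_good}
There is a $C=C(k)$ such that if $K\geq C$, then some $z_*\in G$ satisfies $\nu(B(z_*,2)\setminus G)\leq C/K$.
\end{lemma}

\begin{proof}
The balls whose centers violate (a) lie in $N_{10}(\Om)$ and may be discarded. By \eqref{eqn_minimal} these centers have mass less than $m/K$.

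For each center violating (b), choose a ball which witnesses this. Take a Vitali subfamily $\{B(z_a,t_a)\}$ and let $U=\bigcup_aB(z_a,3t_a)$. We may replace all balls of $\B$ centered in $U$ by the $40$-admissible balls $B(z_a,4t_a)$, whose cost is at most $4^kM^{-1}\nu(U)=\nu(U)/2$. Hence $\nu(U)<2m/K$.

For each center which satisfies (a) and violates (c), choose a witnessing surgery, and again take a Vitali subfamily. By \eqref{eqn_gains} these centers have mass less than $m/(\kappa K)$.

Altogether $\nu(E\setminus G)\leq C_1m/K$ with $C_1=3+\kappa^{-1}$, and so $\nu(G)\geq m/2$ if $K\geq2C_1$. For every $y\in E$ we have $\nu(G\cap B(y,2))\leq4^kM$ by (b). Therefore
$$
\int_G\nu(B(z,2)\setminus G)\,d\nu(z)=\int_{E\setminus G}\nu(G\cap B(y,2))\,d\nu(y)\leq\frac{4^kMC_1m}{K}\,,
$$
and the lemma follows.
\end{proof}

\begin{lemma}[Lower density]\label{lem_density}
If $z\in G$ and $0<t\leq1$, then $\nu(B(z,t+s))\geq c_0t^k$.
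\end{lemma}

\begin{proof}
Let $\psi(t)$ be the cost of the balls of $\B$ with $|z_i-z|<t+r_i$. Then $\psi$ is nondecreasing, and
$$
0<\nu(\{z\})\leq\nu(B(z,t))\leq\psi(t)\leq\nu(B(z,t+s))\,.
$$
Suppose that $\psi(t)\leq c_0t^k$ for some $t\leq1$. Dividing $t$ repeatedly by $6$, we find $T\leq1$ with
$$
\psi(T)\leq c_0T^k\,,\qquad\psi(T/6)>6^{-k}c_0T^k\,.
$$
Say that the $i$th ball {\em crosses} $u$ if $\big||z_i-z|-u\big|<r_i$, and let $b(u)$ be the sum of $r_i^{k-1}$ over these balls. Since
$$
\int_{T/6}^{T/3}b(u)\,du\leq2\psi(T)\,,
$$
there is a $u\in[T/6,T/3]$ with $b(u)<13c_0T^{k-1}$.

By (a) the sphere $\partial B(z,u)$ misses $\Om$, so the crossing balls cover $Y\cap\partial B(z,u)$. Apply Theorem~\ref{thm_llnr}(1) to this subset of $Y\cap\bar B(z,u)$, and compose with the retraction onto $\bar B(z,u)$. The image of the resulting map is covered by finitely many balls centered in $\bar B(z,u)$, of cost less than $I(13c_0)^{k/(k-1)}T^k<1$. These balls are $40$-admissible, so we have a surgery at $(z,u)$.

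Each ball counted in $\psi(u)$ is either inner or crossing, and the crossing balls have cost at most $b(u)^{k/(k-1)}$. By \eqref{eqn_c0} the gain is at least
$$
\psi(u)-(I+1)(13c_0)^{k/(k-1)}T^k\geq\tfrac12\,6^{-k}c_0T^k\geq\kappa\,\psi(T)\geq\kappa\,\nu(B(z,3u))\,.
$$
This contradicts (c).
\end{proof}

\subsection{Proof of Proposition~\ref{prop_decay}}
Suppose the proposition is false. Then for every integer $K\geq40$ there are data violating \eqref{eqn_decay} in which $X$ has no $\eta$-flat $k$-disc. We apply Subsection~\ref{subsec_covers} to each of them, and let $K\to\infty$, so that $s=40/K\to0$. The objects $X,Y,\B,\nu,G,z_*$ depend on $K$, but we suppress this in the notation.

\medskip
{\em Step 1. Passing to a limit.}
Let $S_K=G\cap\bar B(z_*,1)$. If $s\leq t\leq\frac12$, then the balls of radius $2t$ about a $4t$-separated subset of $S_K$ are disjoint and lie in $B(z_*,2)$. By Lemma~\ref{lem_density} and (b), such a subset has at most $2^kM/(c_0t^k)$ points. Thus the finite spaces $S_K$ are uniformly totally bounded.

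After passing to a subsequence, we may embed them in a compact space $W$ so that $S_K\to S$ in the Hausdorff metric, $z_*\to p$, and $\nu|_{S_K}$ converges weakly to a measure $\mu$ on $S$. By Lemma~\ref{lem_good}, the centers in $B(z_*,2)$ which are not good have mass tending to $0$. Hence (b) and Lemma~\ref{lem_density} give
$$
c_0t^k\leq\mu(B(y,t))\leq Mt^k
$$
whenever $y\in S$, $t>0$ and $d(y,p)+t<1$. It follows that $\h^k$ and $\mu$ are comparable on $S\cap B(p,1)$. In particular $S_0=S\cap B(p,\frac34)$ has finite $\h^k$-measure and satisfies \eqref{eqn_lower}.

Every center lies within distance $s$ of $X$. So an $\frac\eta2$-flat $k$-disc in $S$ would give an $\eta$-flat $k$-disc in $X$ for large $K$. We conclude from Lemma~\ref{lem_flat} that
\begin{equation}\label{eqn_lowdim}
\dim\big(S\cap\bar B(p,\tfrac23)\big)\leq k-1\,.
\end{equation}

\medskip
{\em Step 2. A collapsing map.}
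Choose $u\in[\frac14,\frac12]$ such that the sphere of radius $u$ about $p$ is $\mu$-null. By weak convergence and Lemma~\ref{lem_good}, we can fix $\de\in(0,\frac1{10})$ so small that for all large $K$ the shell
$$
\Sigma=\{y\in E:\ u-4\de\leq|y-z_*|\leq u+4\de\}
$$
satisfies
\begin{equation}\label{eqn_shell}
7^kc_0^{-1}\nu(\Sigma)\leq\tfrac14\,5^{-k}c_0\,.
\end{equation}
By \eqref{eqn_lowdim} we may apply Lemma~\ref{lem_cover} to $S\cap\bar B(p,\frac23)\subset W$. This gives sets $C_j$ and a number $\la\in(0,\de/3)$, all independent of $K$.

Let $A_j$ be the set of points of $S_K$ whose distance from $C_j$ in $W$ is less than $\la$. From now on we regard $A_j$ as a subset of $E$. For large $K$ the sets $A_j$ are nonempty, have diameter at most $\de+2\la$, and cover $G\cap\bar B(z_*,\frac12)$. No point of $E$ lies within distance $\la$ of $k+1$ of them, since otherwise a point of $S_K$ would lie within distance $3\la$ of $k+1$ of the sets $C_j$.

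Pick $y_j\in A_j$. Let $\theta_j:E\to[0,1]$ be $2/\la$-Lipschitz, equal to $1$ on $N_{\la/2}(A_j)$ and to $0$ outside $N_\la(A_j)$. Let $\chi:E\to[0,1]$ be $1/\de$-Lipschitz, equal to $1$ on $B(z_*,u)$ and to $0$ outside $B(z_*,u+\de)$. Define $F:E\to E$ by
$$
F(y)=y+\chi(y)\,\frac{\sum_j\theta_j(y)(y_j-y)}{\max\{1,\sum_j\theta_j(y)\}}\,.
$$
Since $|y_j-y|\leq2\de$ wherever $\theta_j(y)>0$, we have:
\begin{enumerate}
\item $F$ moves points by at most $2\de$, and is the identity outside $B(z_*,u+\de)$.
\item $F$ is $L$-Lipschitz, with $L$ independent of $K$.
\item If $y\in B(z_*,u)\cap\bigcup_jN_{\la/2}(A_j)$, then $F(y)$ is a convex combination of at most $k$ of the points $y_j$. These combinations form a polyhedron $P\subset\bar B(z_*,1)$ of dimension at most $k-1$.
\end{enumerate}

\medskip
{\em Step 3. The surgery.}
Put $t=u+\de$, and take $K$ so large that $s<\la/2$. The set $Y\cap\bar B(z_*,t)$ is covered by the balls of $\B$ with centers in $B(z_*,u+2\de)$. We cover their images under $F$ in three groups.

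If the center $z_i$ is not good, we use the ball $B(F(z_i),Lr_i)$. The total cost is at most $L^kC/K$, by Lemma~\ref{lem_good}.

If $z_i$ is good and $|z_i-z_*|\leq u-\de$, then the image lies in $P$. Since $\HC_k(P)=0$, we can cover $P$ by finitely many balls centered in $P$, of cost at most $1/K$.

Among the remaining good centers choose a maximal $4\de$-separated set. The balls of radius $2\de$ about its points are disjoint, lie in $\Sigma$, and have mass at least $c_0\de^k$ each. By (1), the concentric balls of radius $7\de$ cover the images of all the remaining balls of $\B$. Their cost is at most $\frac145^{-k}c_0$, by \eqref{eqn_shell}.

For large $K$ all these balls are $40$-admissible, so we obtain a surgery at $(z_*,t)$ whose new balls have cost at most $\frac125^{-k}c_0$. The balls of $\B$ centered in $B(z_*,\frac14)$ are inner. Since $s<\frac1{20}$, they have cost at least $5^{-k}c_0$ by Lemma~\ref{lem_density}. As $3t<2$, the gain is at least
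$$
\tfrac12\,5^{-k}c_0=\kappa\,2^kM\geq\kappa\,\nu(B(z_*,3t))\,.
$$
This contradicts property (c) of $z_*$, and proves the proposition.\qed

\section{The proof of Theorem~\ref{thm_main}}\label{sec_main}

We first iterate the decay estimate.

\begin{proposition}\label{prop_content}
There are $\eps,c>0$, depending only on $k$ and $\eta$, with the following property. Suppose that $X\subset E$ contains no $\eta$-flat $k$-disc, and that $Y\subset E$ is essential for a $1$-Lipschitz map $f:E\to\R^k$. Then every finite cover of $Y$ by balls $B(x_i,r_i)$ with $x_i\in X$ satisfies
$$
\sum_ir_i^{k+\eps}\geq c\,.
$$
\end{proposition}

\begin{proof}
Take $K$ from Proposition~\ref{prop_decay}, and define $\eps>0$ by $(1-K^{-1})K^\eps=1$. We may assume that $r_i\leq\frac14$ for all $i$. For $j\geq0$ put $s_j=\frac12K^{-j}$ and
$$
\Om_j=N_{s_j/2}\Big(\{|f|\geq1\}\cup\bigcup_{r_i>s_j/2}B(x_i,r_i)\Big)\,,\qquad V_j=V(s_j,\Om_j)\,.
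$$
For large $j$ we have $Y\subset\Om_j$, and hence $V_j=0$.

For $j\geq1$ let $J_j=\{i:s_j/2<r_i\leq s_{j-1}/2\}$. Since $s_j/2+s_{j-1}/4\leq s_{j-1}/2$,
$$
N_{s_{j-1}/4}(\Om_j)\subset\Om_{j-1}\cup\bigcup_{i\in J_j}B(x_i,s_{j-1})\,.
$$
The balls on the right are $s_{j-1}$-admissible, so Proposition~\ref{prop_decay} gives
$$
V_{j-1}\leq(1-K^{-1})V_j+\#J_j\cdot s_{j-1}^k\,.
$$
Multiply by $s_{j-1}^\eps$, and use that $s_{j-1}\leq2Kr_i$ for $i\in J_j$:
$$
s_{j-1}^\eps V_{j-1}\leq s_j^\eps V_j+(2K)^{k+\eps}\sum_{i\in J_j}r_i^{k+\eps}\,.
$$
Summing over $j$ we obtain
$$
2^{-\eps}V_0\leq(2K)^{k+\eps}\sum_ir_i^{k+\eps}\,.
$$

It remains to bound $V_0$ from below. We have $|f|>\frac34$ on $\Om_0$. By Lemma~\ref{lem_essential}(2), $f(Y'\setminus\Om_0)$ contains $[-\frac12,\frac12]^k$ for every essential set $Y'$. The image of a ball of radius $r$ lies in a cube of volume $(2r)^k$. Therefore $V_0\geq2^{-k}$.
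\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Suppose that $\dim X\geq k$ and that $X$ has no $\eta$-flat $k$-disc. By Lemma~\ref{lem_essential}(4), $X$ is essential for a Lipschitz map $f$. Rescale the metric so that $f$ is $1$-Lipschitz, embed $X$ in $E$, and extend $f$. Proposition~\ref{prop_content} with $Y=X$, together with compactness, shows that $\h^{k+\eps}(X)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_hilbert}]
By Theorem~\ref{thm_main} we may assume that $X$ contains a $\de$-flat $k$-disc $\phi:D\to X$, with $\de=\de(k,\eta)$ as small as we wish. Normalize so that the radius is $1$ and $\phi(0)=0$. For $0\leq t\leq1$, the Hilbert space identity
$$
\|x-ty-(1-t)z\|^2=t\|x-y\|^2+(1-t)\|x-z\|^2-t(1-t)\|y-z\|^2
$$
shows that
$$
\phi(tv+(1-t)w)=t\phi(v)+(1-t)\phi(w)+O(\sqrt\de)\,.
$$
Choose an Auerbach basis $e_1,\ldots,e_k$ for the norm of $D$, so that the convex hull of the vectors $\pm e_i$ contains $k^{-1}D$. Let $T$ be the linear map with $Te_i=\phi(e_i)$. Repeated use of the last formula gives $\phi=T+O_k(\sqrt\de)$ on $k^{-1}D$. For small $\de$, it follows that $T$ maps the boundary of $k^{-1}D$ to vectors of length at least $1/(2k)$. So $T(k^{-1}D)$ contains a round $k$-disc of radius $1/(2k)$, and this disc lies within distance $O_k(\sqrt\de)$ of $X$.
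\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_selfsimilar}]
If the second alternative fails, then $X$ contains $\eta_n$-flat $k$-discs $\phi_n$ with $\eta_n\to0$. Their radii $r_n$ are at most $\diam X$. After restricting to concentric discs of a fixed relative size, we may assume that $2r_n\leq r_0$. Compose $\phi_n$ with the embedding in $X$ of the rescaled ball $B(\phi_n(0),2r_n)$. By John's theorem we may take the norms to be uniformly equivalent to the Euclidean norm. A pointwise limit along a nonprincipal ultrafilter is then a bilipschitz embedding of a Euclidean $k$-ball in $X$.
\end{proof}

\section{Uniformly nondegenerate spaces}\label{sec_balls}

In this section we prove Theorem~\ref{thm_balls}. Here every ball carries topology of its own, so we can work directly in $X$.

Assume that no ball of $X$ is $\eta$-flat.

\begin{claim}
There is a $K=K(k,\eta,a)\geq10$ such that for all $x\in X$ and $0<r\leq r_0$, there is a $\rho\in[r/K,r/10]$ for which $\bar B(x,r/2)$ contains at least $2(r/\rho)^k$ points with mutual distances at least $3\rho$.
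\end{claim}

\begin{proof}
Otherwise there are counterexamples $(X_K,x_K)$ with $K\to\infty$, which we rescale so that $r=1$. For $\rho\in[1/K,1/10]$, the ball $\bar B(x_K,\frac12)$ is covered by at most $2\rho^{-k}$ balls of radius $3\rho$. Hence a subsequence of these balls converges, inside a compact space $W$, to a compact set $S$ with $\h^k(S)<\infty$. We may assume that $x_K\to p$. Let $S_0=S\cap B(p,\frac14)$.

Let $y\in S_0$ and $0<t<\frac18$, and choose $y_K\to y$. We claim that
$$
\UW_{k-1}(S\cap\bar B(y,t))\geq at/2\,.
$$
If not, small neighborhoods of the sets $C_j$ from Lemma~\ref{lem_cover} would cover $\bar B(y_K,t/2)$ for large $K$, and would show that this ball has width less than $at/2$.

Thus $S_0$ contains compact sets of dimension at least $k$, and it satisfies \eqref{eqn_lower} by Theorem~\ref{thm_llnr}(2). Apply Lemma~\ref{lem_flat} with $\eta/3$ in place of $\eta$, to get a disc $\phi$ of radius $r'<\frac18$. Approximate $\phi$ uniformly by maps $\phi_K:D\to\bar B(x_K,\frac12)$. For large $K$, the ball $B(\phi_K(0),r')$ of $X_K$ lies in $\bar B(x_K,\frac12)$, and its points are within distance $o(1)$ of $S\cap B(\phi(0),(1+\eta/3)r')$. This ball is therefore $\eta$-flat for large $K$, which is a contradiction.
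\end{proof}

Define $\eps$ by $K^\eps=2$. By the claim, each closed ball of radius $r\leq r_0$ contains at least $(r/\rho)^{k+\eps}$ closed balls of some radius $\rho\in[r/K,r/10]$, with mutual distances at least $\rho$. Call them its children. Start from a ball of radius $r_0$ and mass $1$, and repeatedly divide the mass equally among the children. This gives a probability measure $\sigma$ on a Cantor set $Z\subset X$, for which each ball of radius $r$ in the construction has mass at most $(r/r_0)^{k+\eps}$.

Let $A\subset Z$ be a closed set with at least two points, and let $r$ be the radius of the smallest ball of the construction containing $A$. Then $A$ meets two children, so $\diam A\geq r/K$ and
$$
\sigma(A)\leq(K\diam A/r_0)^{k+\eps}\,.
$$
Since $\sigma$ has no atoms, the mass distribution principle gives $\dim_HX\geq k+\eps$.\qed

\section{Distortion of grids}\label{sec_grids}

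We finish by deducing Theorem~\ref{thm_grids} from Proposition~\ref{prop_content}.

\begin{proof}[Proof of Theorem~\ref{thm_grids}]
Suppose that $X$ has no $\eta$-flat $k$-disc. Passing to the sup norm changes distortions by a factor of at most $\sqrt k$. So after rescaling the grid and $X$, it suffices to bound $L$ from below for a map
$$
h:\tfrac2nQ_n\to X\,,\qquad|v-w|\leq d(h(v),h(w))\leq L|v-w|\,.
$$
We may assume that $L\leq n/2$. Replace $X$ by the finite image of $h$, and embed it in $E$. Extend $h$ to an $L$-Lipschitz map $[-2,2]^k\to E$, and extend the inverse of the original map to a $1$-Lipschitz map $f:E\to\R^k$.

Every $v\in[-2,2]^k$ lies within distance $1/n$ of the grid, so
$$
|f(h(v))-v|\leq(L+1)/n\leq1\,.
$$
On the boundary of the cube, $f\circ h$ therefore has norm at least $1$ and is homotopic to the inclusion in $\R^k\setminus\{0\}$. By degree theory $Y=h([-2,2]^k)$ is essential. It is covered by $(2n+1)^k$ balls of radius $2L/n$ centered in $X$. Proposition~\ref{prop_content} gives
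$$
(2n+1)^k(2L/n)^{k+\eps}\geq c\,.
$$
This proves the first assertion, with $\gamma=\eps/(k+\eps)$.

If (2) fails for a metric space $X$, then $X$ contains $\eta$-flat $k$-discs for every $\eta$. By John's theorem, the unit ball of any norm on $\R^k$ contains a copy of $Q_n$ with distortion at most $\sqrt k$, whose points have mutual distances at least $1/(kn)$. Restricting the discs to these copies and letting $\eta\to0$ with $n$ fixed, we obtain (1).
\end{proof}

\begin{thebibliography}{LLNR22}

\bibitem[ANT13]{ANT} T.~Austin, A.~Naor, and R.~Tessera, \emph{Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces}, Groups Geom. Dyn. \textbf{7} (2013), 497--522.

\bibitem[Azz15]{Az} J.~Azzam, \emph{Hausdorff dimension of wiggly metric spaces}, Ark. Mat. \textbf{53} (2015), 1--36.

\bibitem[AS14]{AS} J.~Azzam and R.~Schul, \emph{A quantitative metric differentiation theorem}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1351--1357.

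\bibitem[Bat20]{Ba} D.~Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. \textbf{224} (2020), 1--65.

\bibitem[BW25]{BW} D.~Bate and J.~Weigt, \emph{Alberti representations, rectifiability of metric spaces and higher integrability of measures satisfying a PDE}, preprint, 2025.

\bibitem[BJ97]{BJ} C.~J. Bishop and P.~W. Jones, \emph{Wiggly sets and limit sets}, Ark. Mat. \textbf{35} (1997), 201--224.

\bibitem[BT01]{BT} C.~J. Bishop and J.~T. Tyson, \emph{Conformal dimension of the antenna set}, Proc. Amer. Math. Soc. \textbf{129} (2001), 3631--3636.

\bibitem[BK02]{BK} M.~Bonk and B.~Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. \textbf{61} (2002), 81--106.

\bibitem[Dav04]{Da} G.~David, \emph{Hausdorff dimension of uniformly non flat sets with topology}, Publ. Mat. \textbf{48} (2004), 187--225.

\bibitem[Fed69]{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

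\bibitem[Gro83]{Gr} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem[HW41]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[Kir94]{Ki} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994), 113--123.

\bibitem[LLNR22]{LLNR} Y.~Liokumovich, B.~Lishak, A.~Nabutovsky, and R.~Rotman, \emph{Filling metric spaces}, Duke Math. J. \textbf{171} (2022), 595--632.

\bibitem[Mat92]{Ma} J.~Matou\v sek, \emph{Ramsey-like properties for bi-Lipschitz mappings of finite metric spaces}, Comment. Math. Univ. Carolin. \textbf{33} (1992), 451--463.

\bibitem[Men09]{Me} M.~Mendel, \emph{Metric dichotomies}, Limits of graphs in group theory and computer science, EPFL Press, 2009, pp.~59--76.

\bibitem[MN13]{MN} M.~Mendel and A.~Naor, \emph{Markov convexity and local rigidity of distorted metrics}, J. Eur. Math. Soc. \textbf{15} (2013), 287--337.

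\bibitem[Szp37]{Sz} E.~Szpilrajn, \emph{La dimension et la mesure}, Fund. Math. \textbf{28} (1937), 81--89.

\bibitem[Vil19]{Vi} M.~Villa, \emph{Sets with topology, the Analyst's TST, and applications}, preprint, 2019.

\bibitem[Wen11]{We} S.~Wenger, \emph{The asymptotic rank of metric spaces}, Comment. Math. Helv. \textbf{86} (2011), 247--275.

\end{thebibliography}

\end{document}
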